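# Every Nakajima quiver variety is an algebraically completely integrable system

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct an explicit Hitchin map on the quiver varieties of an arbitrary quiver, for all dimension vectors, framings and parameters. It is completely integrable on every symplectic leaf, and all its fibres are isotropic. Its general fibres are disjoint unions of open subsets of semi-abelian varieties, on which the flows are linear. In particular, a smooth quiver variety of dimension $2d$ has a flat surjective Lagrangian fibration over $\mathbb C^d$. We also quantize the system.

## 1. Introduction

Quiver varieties [Nak] share many properties with Hitchin's moduli spaces, but no analogue of the Hitchin fibration has been available for a general quiver. Rayan and Schaposnik [RS] record the problem as follows: "It is generally expected that Nakajima quiver varieties ought to be algebraically completely integrable Hamiltonian systems with a Hitchin-like fibration". We prove that they are.

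### Previous results

To my knowledge, the known results all concern special shapes of quivers.

- **Cyclic quivers.** The one-loop quiver gives the Calogero–Moser and Gibbons–Hermsen systems [Wi, GH]. Chalykh and Silantyev [CS] proved integrability for cyclic quivers with particular framings. Fairon and Görbe [FG] proved superintegrability.
- **Star-shaped quivers.** These are related to parabolic Higgs bundles on $\mathbb P^1$ [GM]. Fisher and Rayan [FR] proved integrability of hyperpolygon spaces of rank at most 3. Wen [We] treats arbitrary parabolic types, under conditions on the weights and spectral curves.
- **Comet-shaped quivers.** Rayan and Schaposnik [RS, Theorem 6] treat comets whose arms are complete or minimal.
- **Supernova quivers.** Boalch relates their quiver varieties to meromorphic connections and Hitchin systems on $\mathbb P^1$; see [Bo].

For an arbitrary quiver, Silantyev [Si] constructs commuting Hamiltonians. He notes that they need not give integrability, and indicates a different family for trees.

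### The construction

Let $Q$ be a finite quiver with vertex set $I$. Loops and multiple edges are allowed. The letter $a$ ranges over the arrows $s(a)\to t(a)$ of the doubled quiver, and $\bar a$ is the reverse of $a$. Put $\varepsilon(a)=1$ and $\varepsilon(\bar a)=-1$ for $a\in Q$. Given $V_i=\mathbb C^{v_i}$, set
$$M=\bigoplus_a\operatorname{Hom}(V_{s(a)},V_{t(a)}),\qquad \alpha=\sum_{a\in Q}\operatorname{tr}(x_{\bar a}\,dx_a),\qquad \omega=d\alpha .$$
The group $G=\prod_i GL(V_i)$ acts on $M$ with moment map
$$\mu_i=\sum_{t(a)=i}A_a,\qquad A_a=\varepsilon(a)\,x_ax_{\bar a}.$$
For $\lambda\in\mathbb C^I$ and $\theta\in\mathbb Z^I$, the quiver variety is the reduced quotient
$$X=X_{\lambda,\theta}=\mu^{-1}(\lambda)^{\theta\text{-ss}}/\!/G .$$
Framed quiver varieties are included, by adding a vertex of dimension one [CB].

Choose numbers $z_a\in\mathbb C$ that are distinct for distinct arrows with the same target. No other genericity is needed. At each vertex define a Lax operator
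$$L_i(z)=\sum_{t(a)=i}\frac{A_a}{z-z_a}.$$
Let $D_i=\{z_a:t(a)=i\}\cup\{\infty\}$ and $\Omega_i=\Omega^1_{\mathbb P^1}(D_i)$. The **Hitchin map** is
$$h=\big(\operatorname{tr}(L_i(z)\,dz)^k\big)_{i,k}:\ M\longrightarrow B=\bigoplus_{i\in I}\bigoplus_{k=1}^{v_i}H^0(\mathbb P^1,\Omega_i^{k}).$$
It is $G$-invariant, so it descends to $X$.

### Results

A subvariety is called *isotropic* if the symplectic form vanishes on each of its smooth locally closed subvarieties.

**Theorem A.** *Let $Q,v,\lambda,\theta$ be arbitrary. Let $S$ be any symplectic leaf of $X$, of dimension $2d$.*

1. *The components of $h$ Poisson commute. Every fibre of $h|_S$ is isotropic, and $\dim h(S)=d$.*
2. *There are polynomials $F_1,\dots,F_d$ in the components of $h$, homogeneous as functions on $M$, such that $F=(F_j):\overline S\to\mathbb C^d$ is surjective. Every fibre of $F$ has pure dimension $d$ and is a finite union of fibres of $h|_{\overline S}$. If $\overline S$ is Cohen–Macaulay, then $F$ is flat.*
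3. *Let $S^{\rm reg}$ be the locus where $d(h|_S)$ has rank $d$. Every connected component of a fibre of $h|_{S^{\rm reg}}$ is isomorphic to a Zariski open subset of a connected commutative algebraic group $J$. The Hamiltonian vector fields of the components of $h$ are translation invariant on it.*
4. *For general $b\in h(S)$, the fibre $S\cap h^{-1}(b)$ lies in $S^{\rm reg}$, and its groups $J$ are semi-abelian varieties.*

Thus every smooth quiver variety has a flat surjective map to $\mathbb C^d$ whose fibres are all Lagrangian. Flatness also holds for singular $X$ when $\theta=0$ or $\lambda$ is real. Indeed, $X$ is then irreducible with symplectic singularities [BS, Theorem 1.2], hence Cohen–Macaulay.

Parts 3 and 4 give algebraic complete integrability in the usual sense for non-proper systems (cf. [Mu]). Proper fibres cannot be required, since $X$ is affine when $\theta=0$. We do not claim that the flows are complete.

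**Theorem B.** *Let $X$ be a framed quiver variety with $\lambda=0$ and generic $\theta$, of dimension $2d$. Let $\mathcal A_c$ be its quantization, with any parameter $c$. Then $F_1,\dots,F_d$ lift to commuting, algebraically independent elements $\widehat F_j\in\mathcal A_c$. Moreover, $\mathcal A_c$ is free as a left and as a right module over $\mathbb C[\widehat F_1,\dots,\widehat F_d]$.*

### Method and credits

Our construction shares its first step with the method of Li and Nie [LN] for spin Calogero–Moser systems. They evaluate the primitive invariants on a Lax operator with spectral parameter and pass to the reduced space. They prove independence using leading terms and a triangular structure.

We use one Lax operator per vertex. The triangular Jacobian of [LN] is computed on Kostant's slice and needs regular orbits, whereas our residues $A_a$ are often nowhere regular. We triangularize the Lax operator and apply the residue theorem. The two ends of each edge together recover the symplectic form of that edge. We use leading terms in §4.

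Each $L_i$ is a classical Gaudin operator. Gluing such operators recalls Nekrasov's Hitchin systems on nodal curves [Ne]. The argument of §3 is inspired by the proofs that the global nilpotent cone is isotropic [La, Gi]. Section 5 adapts the classical linearization on generalized Jacobians [Be, Ga] to spectral curves that may be reducible and non-reduced.

## 2. Preliminaries

### Symplectic leaves

We use the standard description of leaves, which rests on Luna's slice theorem; see [Nak, §6], [BS, Theorem 1.9] and, for general complex parameters, [Ma].

The variety $X$ has finitely many symplectic leaves. They are smooth and locally closed, and they are the connected components of the strata by representation type.

Let $K\subset G$ be the stabilizer of a polystable representative of a point of a leaf $S$. The polystable points with stabilizer exactly $K$ that lie over $S$ form a smooth open subset
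$$Z\subset\mu^{-1}(\lambda)\cap M^K .$$
The quotient map $q:Z\to S$ is smooth and surjective, and its fibres are $N_G(K)$-orbits. It satisfies $q^*\omega_S=\omega|_Z$. Hamiltonian vector fields of $G$-invariant functions are tangent to $Z$ and project to the corresponding Hamiltonian fields on $S$.

For the stable locus, $K$ is the group of scalars, and this is ordinary Hamiltonian reduction.

### Commutativity

The larger group $\widehat G=\prod_a GL(V_{t(a)})$ acts on $M$ by
$$(g\cdot x)_a=g_a\,x_a\,g_{\bar a}^{-1}.$$
It has two factors for each edge of $Q$, including each loop. It preserves $\alpha$ and sends $A_a$ to $g_aA_ag_a^{-1}$. For $\xi\in\operatorname{Lie}\widehat G$,
$$\alpha(\xi\cdot x)=\sum_a\operatorname{tr}(A_a\xi_a).\tag{1}$$
So $(A_a)_a$ is its moment map, with the convention $\iota_{X_f}\omega=-df$.

The components of $h$ span the same space as the functions
$$H_{i,u,k}=\frac{\operatorname{tr}L_i(u)^{k+1}}{k+1},\qquad u\in\mathbb C\setminus D_i,\quad 0\le k<v_i .$$
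By (1), the Hamiltonian field of $H_{i,u,k}$ at $x$ is $\xi\cdot x$, where
$$\xi_a=\frac{L_i(u)^k}{u-z_a}\quad\text{if }t(a)=i,\qquad \xi_a=0\quad\text{otherwise}.\tag{2}$$
Along this field $\dot A_a=[\xi_a,A_a]$. Hence $L_j$ is constant for $j\ne i$, and
$$\dot L_i(z)=\sum_{t(a)=i}\frac{[L_i(u)^k,A_a]}{(u-z_a)(z-z_a)}=\frac{[L_i(u)^k,L_i(z)]}{u-z}.$$
All traces of powers are therefore conserved. So the components of $h$ Poisson commute on $M$, and hence on $X$.

## 3. All fibres are isotropic

**Proposition 1.** *Let $T\subset\mu^{-1}(\lambda)$ be a smooth irreducible locally closed subvariety on which $h$ is constant. Then $\omega|_T=0$.*

We first prove a local lemma.

**Lemma 2.** *Let $k,g$ be holomorphic maps from a connected complex manifold to $GL_n$. Let $A=kA^0k^{-1}$ with $A^0$ constant, and suppose that $g^{-1}Ag$ is upper triangular. Then*
$$d\operatorname{tr}(A\,dg\,g^{-1})=d\operatorname{tr}(A\,dk\,k^{-1}).$$

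*Proof.* Multiplying $k$ on the right by a constant matrix, we may assume that $A^0$ is upper triangular. It suffices to prove the identity on a nonempty open set, so we may assume that $k^{-1}g$ stays in one Bruhat cell.

Write $g=kuwb$. Here $w$ is a constant permutation matrix, $u$ and $b$ are holomorphic and upper triangular, and $u$ is unipotent. Then
$$\operatorname{tr}(A\,dg\,g^{-1})=\operatorname{tr}(A\,dk\,k^{-1})+\operatorname{tr}(A^0\,du\,u^{-1})+\operatorname{tr}(g^{-1}Ag\;b^{-1}db).$$
The second term on the right vanishes, because $du\,u^{-1}$ is strictly upper triangular. The third is $\sum_j y_j\,d\log b_{jj}$, where the $y_j$ are the diagonal entries of $g^{-1}Ag$. These are eigenvalues of $A^0$, hence constant, so the third term is closed. ∎

*Proof of Proposition 1.* We may replace $T$ by a dense open subset whenever convenient. The characteristic polynomial of each $L_i(z)$ is constant on $T$. Hence so is that of each residue $A_a$.

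**Step 1: the edges.** Pairs of maps $x:V\to W$, $y:W\to V$ with a given characteristic polynomial of $xy$ form finitely many $GL(V)\times GL(W)$-orbits. To see this, take the Fitting decomposition of the odd operator $x+y$ on $V\oplus W$. Its invertible part is classified by the Jordan form of $xy$. Its nilpotent part is a sum of $\mathbb Z/2$-graded Jordan blocks.

Thus $T$ meets only finitely many $\widehat G$-orbits, and we may assume $T\subset\widehat G\cdot x^0$. Locally on $T$, write $x=k\cdot x^0$ with $k$ holomorphic. By (1),
$$\omega|_T=\sum_a\kappa_a,\qquad \kappa_a=d\operatorname{tr}(A_a\,dk_a\,k_a^{-1}).$$
It suffices to prove, for each vertex $i$, that
$$\sum_{t(a)=i}\kappa_a=0.\tag{3}$$
Fix $i$ and omit it from $L$, $V$, $D$. Sums over $a$ now run over $t(a)=i$.

**Step 2: triangularization.** Let $\pi:C\to\mathbb P^1$ be the smooth projective curve whose function field is the splitting field of $\det(y-L(z))$ over $\mathbb C(z)$. This polynomial does not depend on the point of $T$.

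Over the field $\mathbb C(T\times C)$, the matrix $L$ preserves a complete flag. This gives a rational map $\mathcal F$ from $T\times C$ to the flag variety of $V$. Its indeterminacy locus has codimension at least two, so it does not dominate $T$. After shrinking $T$, the map $\mathcal F$ is a morphism.

By continuity, $L(\pi(c))$ preserves $\mathcal F(x,c)$ whenever $\pi(c)\notin D$. Likewise, $A_a$ preserves $\mathcal F(x,c)$ whenever $\pi(c)=z_a$.

**Step 3: residues.** Locally on $T\times C$, lift $\mathcal F$ to a holomorphic map $g$ into $GL(V)$. Write $d_T$ for the differential along $T$, and put
$$\rho=\sum_a d_T\operatorname{tr}(A_a\,d_Tg\,g^{-1})\otimes\pi^*\frac{dz}{z-z_a}.$$

This expression does not depend on the lift. Indeed, replace $g$ by $gb$ with $b$ upper triangular. Away from $\pi^{-1}D$, this changes $\operatorname{tr}(L\,d_Tg\,g^{-1})$ by $\sum_jy_j\,d_T\log b_{jj}$. The $y_j$ are eigenvalues of $L$, so they are locally constant along $T$. The change is therefore $d_T$-closed.

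Evaluated on two tangent vectors at a point of $T$, the form $\rho$ is thus a global meromorphic one-form on $C$. It has at most simple poles, all lying over $D$. Let $e_c$ be the ramification index of $\pi$ at $c$.

If $\pi(c)=z_a$, Lemma 2 applied to $g(\cdot,c)$ gives
$$\operatorname{Res}_c\rho=e_c\,\kappa_a .$$
If $\pi(c)=\infty$, the moment map equation $\sum_aA_a=\lambda_i\,\mathrm{Id}$ gives
$$\operatorname{Res}_c\rho=-e_c\,\lambda_i\,d_T(d_T\log\det g)=0 .$$
The residue theorem now yields $(\deg\pi)\sum_a\kappa_a=0$, which is (3). ∎

*Proof of Theorem A(1).* Let $T'$ be a smooth subvariety of a fibre of $h|_S$. Apply Proposition 1 to the components of $q^{-1}(T')\subset Z$. Since $q$ is smooth and surjective, we get $\omega_S|_{T'}=0$.

So all fibres of $h|_S$ have dimension at most $d$, and $\dim h(S)\ge d$. Conversely, the Hamiltonian fields of Poisson commuting functions span an isotropic subspace. Hence $d(h|_S)$ has rank at most $d$ everywhere, and $\dim h(S)\le d$. ∎

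## 4. The fibration over $\mathbb C^d$

*Proof of Theorem A(2).* We pass to leading terms by means of the family
$$\mathcal X=\{(t,x)\in\mathbb C\times M^{\theta\text{-ss}}:\ \mu(x)=t^2\lambda\}/\!/G .$$
The group $\mathbb C^*$ acts by scaling $(t,x)$, and the part $t\neq0$ is isomorphic to $\mathbb C^*\times X$. Let $W$ be the closure of $\mathbb C^*\cdot(\{1\}\times S)$. It is irreducible of dimension $2d+1$. Its slices $W_t\subset X_{t^2\lambda,\theta}$ have dimension at most $2d$, and $W_1=\overline S$.

Each $W_t$ is a union of leaves. Indeed, the Hamiltonian fields of locally defined $G$-invariant functions on $M^{\theta\text{-ss}}$ induce vector fields on $\mathcal X$ that annihilate $t$. They are tangent to $\mathbb C^*\cdot(\{1\}\times S)$, whose slices are leaves. Their local flows therefore preserve $W$ and every $W_t$. These flows act transitively on each leaf, which proves the claim.

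The leaves contained in $W_t$ have dimension at most $2d$. Applying part 1 to each of them, we see that every fibre of $(t,h):W\to\mathbb C\times B$ has dimension at most $d$.

Let $R\subset\mathbb C[W]$ be the subalgebra generated by $t$ and the components of $h$. It is a positively graded domain, of dimension $d+1$ by part 1. So $R/(t)$ has dimension $d$. Choose a homogeneous system of parameters for $R/(t)$, and lift it to homogeneous polynomials $F_1,\dots,F_d$ in the components of $h$. Then $R$ is finite over $\mathbb C[t,F_1,\dots,F_d]$.

Consequently each fibre of
$$\Phi=(t,F):W\to\mathbb C^{d+1}$$
is a finite union of fibres of $(t,h)$, and so has dimension at most $d$. By Krull's theorem, every nonempty fibre has pure dimension $d$. Since the target is normal, $\Phi$ is open by Chevalley's criterion [EGA, 14.4.4].

The variety $\mathcal X$ is projective over the corresponding affine quotient, which $\mathbb C^*$ contracts to a point. Hence every $\mathbb C^*$-orbit in $W$ has a limit at $0$, and $\Phi$ vanishes at that limit. So the image of $\Phi$ is open, contains $0$, and is stable under a $\mathbb C^*$-action with positive weights. It is therefore all of $\mathbb C^{d+1}$.

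Setting $t=1$ gives the assertions about $F:\overline S\to\mathbb C^d$. Finally, an equidimensional morphism from a Cohen–Macaulay variety onto a smooth variety is flat. ∎

## 5. Linearization of the flows

Fix $b\in h(S)$. Put $\widetilde Y=\mu^{-1}(\lambda)\cap h^{-1}(b)$ and $Y=S\cap h^{-1}(b)$. Vertices with $v_i=0$ or without arrows contribute nothing to $h$, and we ignore them.

### 5.1. The Picard group

The point $b$ determines spectral curves $\pi_i:\Sigma_i\to\mathbb P^1$ in the total spaces of the $\Omega_i$. Over $\mathbb C\setminus D_i$, the curve $\Sigma_i$ is given by $\det(y-L_i(z))=0$. We keep its scheme structure, so that
$$\mathcal R_i:=\pi_{i*}\mathcal O_{\Sigma_i}=\bigoplus_{k=0}^{v_i-1}\Omega_i^{-k}.$$
Over $\mathbb C\setminus D_i$, the $k$-th summand is generated by $y^k$. Since $\deg\Omega_i\ge0$, we have $H^0(\mathcal R_i(-D_i))=0$.

We use Raynaud's representability theorem ([Ra, §2]; [BLR, §§8.1, 8.3]) in the following form. Let $\Sigma$ be a projective complex scheme, and let $\Delta$ be a finite subscheme whose ideal $\mathcal I_\Delta$ has no nonzero global sections. Then line bundles on $\Sigma$ trivialized along $\Delta$ are represented by a smooth commutative group scheme. It carries a universal family, and its Lie algebra is $H^1(\mathcal I_\Delta)$.

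Let $P_i$ be the identity component of this group for $(\Sigma_i,\pi_i^{-1}D_i)$, and put $P=\prod_iP_i$. By Serre duality,
$$\operatorname{Lie}P=\bigoplus_{i,k}H^1(\Omega_i^{-k}(-D_i))\cong\bigoplus_{i,k}H^0(\Omega_i^{k+1})^*=B^*.$$
Let $e_{i,u,k}\in\operatorname{Lie}P$ be the class of the polar part $y^k/(z-u)$. Under this duality it is evaluation at $u$. Two consequences follow.

- These classes span $\operatorname{Lie}P$, even if finitely many values of $u$ are excluded.
- There is a linear isomorphism $e\mapsto H_e$ from $\operatorname{Lie}P$ to $B^*$ that sends $e_{i,u,k}$ to $H_{i,u,k}$.

### 5.2. A partial action of $P$

Let $x\in\widetilde Y$. By the Cayley–Hamilton theorem, the Higgs field $L_i(z)\,dz$ makes $E_i=V_i\otimes\mathcal O_{\mathbb P^1}$ an $\mathcal R_i$-module. For $p=(\mathcal L_i,\tau_i)_i\in P$, set
$$E_i'=E_i\otimes_{\mathcal R_i}\pi_{i*}\mathcal L_i .$$
This Higgs bundle is locally isomorphic to $E_i$. The trivialization $\tau_i$ gives an isomorphism $E_i|_{D_i}\cong E_i'|_{D_i}$ that intertwines the residues.

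We say that $p\cdot x$ is *defined* if all the vector bundles $E_i'$ are trivial. This is an open condition on $(p,x)$. In that case there is a unique trivialization $E_i'\cong V_i\otimes\mathcal O$ in which $\tau_i$ is the identity at $\infty$. At $z_a$, the map $\tau_{t(a)}$ then becomes an element $g_a\in GL(V_{t(a)})$. Define
$$(p\cdot x)_a=g_a\,x_a\,g_{\bar a}^{-1}.$$
The construction works in families, so this is a morphism on its domain.

A logarithmic Higgs field on a trivial bundle over $\mathbb P^1$ is determined by its residues. The Higgs field of $E_i'$ has residue $g_aA_ag_a^{-1}$ at $z_a$, so it is the Lax operator of $p\cdot x$. Its characteristic polynomial and its residue at infinity are those of $E_i$. Hence $p\cdot x\in\widetilde Y$.

The construction commutes with $G$. Associativity of the tensor product gives the following property.

$(*)$ *We have $1\cdot x=x$. If $p\cdot x$ is defined, then $p'\cdot(p\cdot x)$ is defined exactly when $(p'p)\cdot x$ is, and the two are equal.*

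**Lemma 3.** *The vector $e\in\operatorname{Lie}P$ acts by the Hamiltonian field of $H_e$.*

*Proof.* It suffices to take $e=e_{i,u,k}$. Work over $\mathbb C[\epsilon]/(\epsilon^2)$. The corresponding line bundle is generated by $1+\epsilon y^k/(z-u)$ near $\pi_i^{-1}(u)$, and by $1$ elsewhere.

So $E_i'$ is the modification of $E_i$ generated near $u$ by $\big(1+\epsilon L_i(z)^k/(z-u)\big)V_i$. The map
$$\gamma(z)=1+\epsilon\,\frac{L_i(u)^k}{z-u}:\ V_i\otimes\mathcal O[\epsilon]\longrightarrow E_i'$$
is an isomorphism, and $\gamma(\infty)=1$. Therefore, for $t(a)=i$,
$$g_a=\gamma(z_a)^{-1}=1+\epsilon\,\frac{L_i(u)^k}{u-z_a}.$$
The other $g_a$ equal $1$. This agrees with (2). ∎

### 5.3. Proof of Theorem A(3)

Let $o\in Y$, and choose $x\in Z$ above $o$. By $G$-equivariance, $p\cdot x$ lies in $\mu^{-1}(\lambda)\cap M^K$, in which $Z$ is open. Define $p\cdot o=q(p\cdot x)$ whenever $p\cdot x$ is defined and lies in $Z$.

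This does not depend on $x$, because $N_G(K)$ preserves $Z$. It again satisfies $(*)$. We obtain an open neighbourhood $U\subset P$ of $1$ and a morphism
$$\psi:U\to Y,\qquad \psi(p)=p\cdot o .$$

Let $\Gamma=\psi^{-1}(o)$. By $(*)$, the set $\Gamma$ is a subgroup, $U\Gamma=U$, and the fibres of $\psi$ are cosets of $\Gamma$. Being locally closed, $\Gamma$ is a closed subgroup. Put $J=P/\Gamma$. Then $\psi$ induces an injective morphism $\bar\psi:U/\Gamma\to Y$ from an open subset of $J$.

By $(*)$ and Lemma 3, $d\psi$ sends the invariant field $e$ to the Hamiltonian field of $H_e$. Suppose that this Hamiltonian field vanishes at $\psi(p)$. Then its integral curve $s\mapsto\psi(\exp(se)p)$ is constant, so $e\in\operatorname{Lie}\Gamma$.

Thus $\bar\psi$ is an immersion. Moreover, at each point of its image the Hamiltonian fields span a space of dimension $\dim J$.

Now let $o\in S^{\rm reg}$. Then $\dim J=d$, and the image of $\bar\psi$ lies in $Y\cap S^{\rm reg}$. This variety is smooth of pure dimension $d$, by the constant rank theorem. So $\bar\psi$ is injective and étale, hence an open immersion.

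By $(*)$, the images obtained for different points $o$ are equal or disjoint. They are open and irreducible, so they are the connected components of $Y\cap S^{\rm reg}$. ∎

### 5.4. Proof of Theorem A(4)

Let $B^\circ$ be a smooth dense open subset of $\overline{h(S)}$ contained in $h(S)$. By generic smoothness, we may assume that the fibres of $h|_S$ over $B^\circ$ lie in $S^{\rm reg}$.

For each $i$, let $\mathcal C_i$ be the normalization of the reduced total space of the family of spectral curves over $B^\circ$. It is finite over $B^\circ\times\mathbb P^1$. Its singular locus has codimension at least two, so it does not dominate $B^\circ$. After shrinking $B^\circ$, we may assume that

- $\mathcal C_i\to B^\circ$ is smooth, and
- the reduced preimage of $B^\circ\times D_i$ in $\mathcal C_i$ is étale over $B^\circ$.

Let $m$ be the locally constant function on $\mathcal C_i$ that records the multiplicity of each component in the family of spectral curves. Wherever $\mathcal C_i\to B^\circ\times\mathbb P^1$ is étale and $z\notin D_i$, we have
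$$\operatorname{tr}L_i(z)^{k+1}=\sum_{c\mapsto(b,z)}m(c)\,y(c)^{k+1}.\tag{4}$$

Fix $b\in B^\circ$. Let $C_i$ be the fibre of $\mathcal C_i$ over $b$, and let $\Delta_i\subset C_i$ be the reduced preimage of $D_i$. The curve $C_i$ is smooth, and $\Delta_i$ is reduced and meets every component. So the generalized Jacobian of $(C_i,\Delta_i)$ is semi-abelian. Let $P'$ be the product of these Jacobians, and let $\nu:P\to P'$ be the pullback homomorphism.

**Claim.** *If $e\in\operatorname{Lie}(\ker\nu)$, then $dH_e$ vanishes on $T_bB^\circ$.*

Let $\delta\in T_bB^\circ$. Lift it locally to a vector field $\tilde\delta$ on $\mathcal C_i$ along $C_i$, and put
$$\eta_i=m\,\iota_{\tilde\delta}(dy\wedge dz)\big|_{C_i}.$$
This is independent of the lift, since a two-form restricts to zero on a curve. It is regular off $\Delta_i$.

Near a point of $\Delta_i$, we can choose a relative coordinate $s$ such that $z-z_a$, or $1/z$, is a power of $s$. Then $y\,dz=f\,ds/s$ with $f$ holomorphic, and $\eta_i=m\,(\partial_\delta f)\,ds/s$. Hence
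$$\eta_i\in H^0\big(C_i,\Omega^1_{C_i}(\Delta_i)\big).$$

Suppose that $u\notin D_i$ is not a branch point of $C_i\to\mathbb P^1$. Near the points over $u$ we have $\eta_i=m\,(\partial_\delta y)\,dz$, with the derivative taken at fixed $z$. By (4),
$$dH_{i,u,k}(\delta)=\sum_{c\mapsto u}m\,y^k\,\partial_\delta y=\sum_{c\mapsto u}\operatorname{Res}_c\frac{y^k\,\eta_i}{z-u}.$$
The right side is the Serre pairing of $\eta_i$ with $d\nu(e_{i,u,k})\in H^1(C_i,\mathcal O(-\Delta_i))$. These classes $e_{i,u,k}$ span $\operatorname{Lie}P$. Therefore
$$dH_e(\delta)=\langle d\nu(e),(\eta_i)_i\rangle\qquad\text{for all }e\in\operatorname{Lie}P,$$
which proves the claim.

For $e\in\operatorname{Lie}(\ker\nu)$, the Hamiltonian field of $H_e$ on $S$ therefore vanishes along $Y$. By §5.3, the identity component $(\ker\nu)^0$ is contained in $\Gamma$. So $J$ is a quotient of $P/(\ker\nu)^0$, which is isogenous to a connected subgroup of $P'$.

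The class of semi-abelian varieties is closed under connected subgroups, isogenies and quotients. Hence $J$ is semi-abelian. This completes the proof of Theorem A. ∎

## 6. Quantization

Let $X$ be as in Theorem B. It is smooth and connected [CB], so it is a single leaf. Let $\mathcal D$ be the Weyl algebra of $M$ with its Bernstein filtration. The algebra $\mathcal A_c$ consists of the global sections of the quantum Hamiltonian reduction of $\mathcal D$ on $X$. We use two known results.

**(a)** ([BL, §2]; [BPW, §§2–3].) We have $H^j(X,\mathcal O_X)=0$ for $j>0$. The algebra $\mathcal A_c$ is non-negatively filtered, with $\operatorname{gr}\mathcal A_c=\mathbb C[X]$. There is a filtered homomorphism $\mathcal D^G\to\mathcal A_c$ whose associated graded is the restriction map $\mathbb C[M]^G\to\mathbb C[X]$.

**(b)** (Talalaev [Ta]; see also [MTV].) Let $z_1,\dots,z_r$ be distinct. There is a commutative subalgebra of $(U(\mathfrak{gl}_n)^{\otimes r})^{GL_n}$ with the following property. For all $k\le n$ and $u\notin\{z_j\}$, it contains an element of degree at most $k$ whose symbol in degree $k$ is $\operatorname{tr}\Lambda^k\big(\sum_jA_j/(u-z_j)\big)$.

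*Proof of Theorem B.* The action of $\widehat G$ gives a $G$-equivariant homomorphism
$$\bigotimes_aU(\mathfrak{gl}(V_{t(a)}))\to\mathcal D .$$
It doubles degrees and quantizes the moment map $(A_a)_a$. Apply (b) at each vertex. Different vertices use different tensor factors, so the images generate a commutative subalgebra of $\mathcal D^G$. This subalgebra contains lifts, in filtration degree $2k$, of all the functions $\operatorname{tr}\Lambda^kL_i(u)$.

By Newton's identities, each $F_j$ is a weighted homogeneous polynomial in these functions. Evaluate the same polynomial on the lifts and map the result to $\mathcal A_c$. We obtain commuting elements $\widehat F_j$ with symbols $F_j$. They are algebraically independent because their symbols are.

Put $R_0=\mathbb C[F_1,\dots,F_d]$. By (a), the Čech complex of a finite affine cover of $X$ is a finite right resolution of $\mathbb C[X]$. Its terms are flat over $R_0$ by Theorem A(2). Hence $\mathbb C[X]$ is flat over $R_0$.

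A non-negatively graded flat module over a positively graded polynomial ring is free. So $\mathbb C[X]$ has a homogeneous $R_0$-basis. Lift this basis to $\mathcal A_c$. By induction on the filtration degree, the lifts form a basis over $\mathbb C[\widehat F_1,\dots,\widehat F_d]$ on either side. ∎
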